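\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\title{The Poincar\'e sphere, splicing, and dense subgroups of $\mathrm{SL}(2,\mathbb{C})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
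\newcommand{\bC}{\overline{C}}

\begin{document}

\begin{abstract}
Zentner proved that every integer homology 3-sphere other than $S^3$ has an irreducible $\SL(2,\C)$ representation, but this representation may have finite image. We prove that every homology sphere other than $S^3$ and the Poincar\'e sphere has one with Zariski dense, unbounded image. In particular, its fundamental group surjects onto $\PSL(2,p)$ for a positive proportion of primes $p$. The main step is to find a curve of characters for any splice of knots in $S^3$ or the Poincar\'e sphere. Following the strategy by which Baldwin and Sivek characterized torus knots, we show that a shortage of representations produces an instanton L-space surgery, and that this forces a knot exterior to be that of the trefoil.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The fundamental group of an integer homology 3-sphere $Y$ is perfect. A proper algebraic subgroup of $\SL(2,\C)$ is either finite or solvable, so there are just three possibilities for the image of a representation
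\[ \rho:\pi_1(Y)\to\SL(2,\C). \]
It is trivial, it is the binary icosahedral group of order 120, or it is Zariski dense.

Zentner \cite{zentner} proved that $S^3$ is the only homology sphere for which every $\rho$ is of the first kind. The Poincar\'e sphere $P=\pm\Sigma(2,3,5)$ has only representations of the first two kinds, and it is natural to ask whether it is alone in this. The known proofs of Zentner's theorem \cite{zentner,lpcz,bs-splicing} do not say. They work by pulling back representations along degree-one maps, and if $Y$ maps to $P$ then they may return only the icosahedral representations. Boileau and Boyer, in their work on the Tits alternative, likewise have to allow for a homology sphere whose nontrivial $\SU(2)$ representations are all icosahedral \cite[Lemma~5.1]{boileau-boyer}. Our main result settles the question for $\SL(2,\C)$:

\begin{theorem}\label{thm:main}
Let $Y$ be an integer homology 3-sphere other than $S^3$ and $P$. Then there is a representation $\pi_1(Y)\to\SL(2,\C)$ whose image is Zariski dense and is not conjugate into $\SU(2)$.
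\end{theorem}

That is, $\SL(2,\C)$ representations detect the Poincar\'e sphere as well as $S^3$. These are the only homology spheres whose fundamental groups fix a point in every isometric action on hyperbolic 3-space.

A dense representation, unlike an icosahedral one, gives rise to infinitely many finite simple quotients. Long and Reid \cite{long-reid} used this to study simple quotients of hyperbolic 3-manifold groups. For homology spheres we can drop the geometric hypothesis:

\begin{corollary}\label{cor:quotients}
Let $Y$ be an integer homology 3-sphere other than $S^3$ and $P$. Then $\pi_1(Y)$ surjects onto $\PSL(2,p)$ for all $p$ in a set of primes of positive density.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a dichotomy for the $\SL(2,\C)$ character variety $X(Y)$:

\begin{theorem}\label{thm:dichotomy}
If $Y$ is an integer homology 3-sphere with infinite fundamental group, then either:
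\begin{itemize}
\item $X(Y)$ has positive dimension, or
\item $Y$ admits a degree-one map onto a hyperbolic homology sphere, or onto a Brieskorn sphere with infinite fundamental group.
\end{itemize}
\end{theorem}

The substance of this dichotomy is a statement about splicing. Call a knot in a homology sphere \emph{essential} if its exterior is irreducible and has incompressible boundary. The \emph{splice} of two knots is the union of their exteriors, with the meridian of each glued to the longitude of the other.

\begin{theorem}\label{thm:splice}
Let $K_1\subset Y_1$ and $K_2\subset Y_2$ be essential knots, where each $Y_i$ is $S^3$ or $P$. Then their splice $Y$ has an $\SL(2,\C)$ representation which is irreducible on both knot exteriors, and $X(Y)$ has positive dimension.
\end{theorem}

For $Y_1=Y_2=S^3$ this is due to Zentner \cite{zentner}. His argument was extended by Lidman, Pinz\'on-Caicedo, and Zentner \cite{lpcz} and by Ghosh, Sivek, and Zentner \cite{gsz}, but in each case to ambient manifolds $Y_i$ with no irreducible $\SU(2)$ representations. That hypothesis is what forces the representation varieties of the two exteriors to meet. It fails for $P$, and the icosahedral representations leave gaps through which the two varieties might slip past each other. We show that this can happen in $\SU(2)$ only if one exterior is that of a trefoil.

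The representations that we use for trefoils and for hyperbolic manifolds are not unitary, so we leave the following open:

\begin{question}
Does every toroidal homology sphere have an $\SU(2)$ representation with infinite image?
\end{question}

Some hypothesis on homology is needed in Theorem~\ref{thm:main}, since Motegi \cite{motegi} found toroidal manifolds with no irreducible $\SL(2,\C)$ representations at all. On the other hand, Zentner's theorem has been extended to manifolds with $|H_1|<5$ \cite{gsz,gsz2}, which suggests:

\begin{question}
Suppose that $|H_1(Y)|<5$ and that $\pi_1(Y)$ is not virtually solvable or finite. Must $\pi_1(Y)$ have a Zariski dense $\SL(2,\C)$ representation?
\end{question}

\subsection{Proof sketch}

We follow the plan that Baldwin and Sivek \cite{bs-torus} used to show that only torus knots have infinitely many $\SL(2,\C)$-abelian surgeries. They use geometrization to dispose of the hyperbolic case, and pinching to pass to a minimal counterexample. They then turn the absence of representations into an instanton L-space surgery, and get a contradiction from the rigidity of L-space knots and the fact that the representations of a torus knot lie along a line.

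Here a minimal counterexample is a splice as in Theorem~\ref{thm:splice}. We record the boundary values of the irreducible $\SU(2)$ representations of each exterior in a square. If the first set crosses the square vertically and the second crosses it horizontally, then they meet and we are done. Otherwise one of them misses some path across the square. We push the representations of a surgery solid torus along this path by a holonomy perturbation, a technique of Floer and Kronheimer--Mrowka \cite{braam-donaldson,km-su2} developed further in \cite{zentner,sz-pillowcase}. This bounds the instanton homology of a surgery by the number of icosahedral representations that we are unable to avoid (Proposition~\ref{prop:test}).

There are then two cases. In one, the $\frac14$-surgery has too little instanton homology, which we see by refining a cabling argument from \cite{lpcz} (Lemma~\ref{lem:cable}). In the other, a $\pm1$-surgery is an instanton L-space, so the knot is fibered by work of Li and Ye \cite{li-ye} and its exterior turns out to be that of a trefoil (Proposition~\ref{prop:trefoil}). Finally, the $\SL(2,\C)$ representations of the trefoil fill out enough of a line to cross the square after all.

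\subsection{Organization}
In \S\ref{sec:prelim}, we collect what we need about instanton homology, L-space knots, and boundary values of representations. In \S\ref{sec:test}, we bound the instanton homology of surgeries on knots in $S^3$ and $P$. We use this bound in \S\ref{sec:splice} to prove Theorem~\ref{thm:splice}. In \S\ref{sec:main}, we prove Theorems~\ref{thm:dichotomy} and \ref{thm:main} and Corollary~\ref{cor:quotients}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is a knot in a homology sphere $Y$, with exterior $M$, meridian $\mu$, longitude $\lambda$, and symmetrized Alexander polynomial $\Delta_K(t)$. We write $Y_r(K)$ for the $r$-surgery on $K$. Floer homology groups have complex coefficients. None of our statements depends on the orientations of $Y$, $\mu$, or $\lambda$.

The group $\pi_1(P)$ is the binary icosahedral group. It has two conjugacy classes of irreducible $\SU(2)$ representations, and both are faithful. If $e^{iy}$ is an eigenvalue of a matrix in the image of either one, then $e^{2iy}$ has order $1$, $2$, $3$, or $5$.

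\subsection{Instanton homology}

Let $I_*(Y)$ be Floer's instanton homology \cite{floer}, whose generators are the irreducible critical points of a perturbed Chern--Simons functional. Thus $I_*(S^3)=0$ and $\dim I_*(P)=2$. If $H_1(W)\cong\Z$, we let $I^w_*(W)$ be the relatively $\Z/8$-graded instanton homology of the nontrivial admissible bundle over $W$. The following facts are due to Taubes \cite{taubes} and Floer \cite{braam-donaldson}:

\begin{theorem}\label{thm:floer}
Let $K$ be a knot in a homology sphere $Y$. Then:
\begin{itemize}
\item $\chi(I_*(Y))$ is twice the Casson invariant up to sign, so $\dim I_*(Y)$ is even;
\item for either sign, $I_*(Y)$, $I^w_*(Y_0(K))$, and $I_*(Y_{\pm1}(K))$ form an exact triangle;
\item $\chi(I^w_*(Y_0(K)))=\pm\Delta_K''(1)$.
\end{itemize}
\end{theorem}

We also need a quantitative form of Kronheimer and Mrowka's nonvanishing theorem.

\begin{lemma}\label{lem:four}
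Let $W$ be a closed, irreducible 3-manifold with $H_1(W)\cong\Z$ and nonzero Thurston norm. Then $\dim I^w_*(W)\geq4$, and if equality holds then $\chi(I^w_*(W))=\pm4$.
\end{lemma}

\begin{proof}
Take a connected, norm-minimizing surface $R$ generating $H_2(W)$, so that $g=g(R)\geq2$. It determines an operator of degree $-2$ on $I^w_*(W)$, whose generalized $(2g-2)$-eigenspace is nonzero by \cite[Theorem~7.21]{km-excision}. Consider the automorphism of $I^w_*(W)$ that multiplies the part in grading $d$ by $e^{\pi id/4}$. Conjugation by it multiplies our operator by $\pm i$. The generalized eigenspaces for the four distinct eigenvalues $i^r(2g-2)$ are therefore isomorphic as $\Z/2$-graded vector spaces, and both claims follow.
\end{proof}

The cable in the next proof was used in the same way in \cite[Theorem~1.3]{lpcz}, for manifolds with $I_*(Y)=0$.

\begin{lemma}\label{lem:cable}
If $K\subset Y$ is an essential knot, then
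\[ \dim I_*(Y)+\dim I_*(Y_{\pm1/4}(K))>4. \]
\end{lemma}

\begin{proof}
After reversing the orientation of $Y$ if necessary, we may take the slope to be $+\frac14$. Let $K'$ be the cable of $K$ with winding number $2$ and slope $\frac12$, and let $W=Y_0(K')$. By \cite[\S7]{g2}, we have $Y_1(K')\cong Y_{1/4}(K)$, and $W$ is the union of $M$ and a Seifert fibered space with incompressible boundary. Thus $W$ is irreducible.

A generator of $H^1(W)$ restricts to twice a generator of $H^1(M)$. This class has positive Thurston norm on $M$, because $K$ has genus at least one. Since $\partial M$ is incompressible in $W$, the Thurston norm of $W$ is nonzero.

Now $\Delta_{K'}(t)=\Delta_K(t^2)$ and $\Delta''_K(1)$ is even, so
\[ \chi(I^w_*(W))=\pm4\Delta''_K(1) \]
is a multiple of $8$. Lemma~\ref{lem:four} then says that $\dim I^w_*(W)>4$, and we conclude by the exact triangle for $K'$.
\end{proof}

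\subsection{Instanton L-space knots}

A homology sphere is an \emph{instanton L-space} if its framed instanton homology $I^\#$ \cite{km-yaft} is 1-dimensional. The Poincar\'e sphere is one, as it is $1$-surgery on a trefoil \cite[Theorem~1.15]{bs-lspace}. Li and Ye proved the following about instanton knot homology in \cite[\S5]{li-ye}; the case $Y=S^3$ is one of the main inputs to \cite{bs-torus}.

\begin{theorem}\label{thm:li-ye}
Let $Y$ be an integer homology sphere and $K\subset Y$ a knot. If $Y$ and $Y_n(K)$ are instanton L-spaces for some integer $n\neq0$, then $\dim\KHI(Y,K,j)\leq1$ for every Alexander grading $j$.
\end{theorem}

\begin{proposition}\label{prop:trefoil}
Let $K\subset P$ be an essential knot. Suppose that $Y'=P_{\pm1}(K)$ is an instanton L-space with $I_*(Y')=0$. Then $M$ is homeomorphic to the exterior of a trefoil.
\end{proposition}

\begin{proof}
Let $F$ be a Seifert surface of minimal genus $g\geq1$. The group $\KHI(P,K,g)$ is the sutured instanton homology of the complement of $F$, which is nonzero since this complement is taut \cite[\S7]{km-excision}. By Theorem~\ref{thm:li-ye} it is 1-dimensional. The graded Euler characteristic of $\KHI$ is $\pm\Delta_K(t)$ \cite{km-alexander,lim}, so $\Delta_K(t)$ is monic of degree $g$, and the complement of $F$ is a homology product. It is then a product by \cite[Theorem~7.18]{km-excision}. Thus $K$ is fibered.

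It follows that $P_0(K)$ is a surface bundle with fiber of genus $g$. The exact triangle gives $\dim I^w_*(P_0(K))=2$, so $g=1$ by Lemma~\ref{lem:four}. A once-punctured torus bundle with $H_1\cong\Z$ has monodromy of trace $1$ or $3$, and so is the exterior of a trefoil or of the figure eight knot. No surgery on the figure eight is $P$: its nontrivial homology sphere surgeries are hyperbolic or $\pm\Sigma(2,3,7)$.
\end{proof}

\subsection{Boundary values}

Given $(x,y)\in\R^2$, let $\chi_{x,y}$ be the representation of $\pi_1(\partial M)$ with
\[ \chi_{x,y}(\mu)=\diag(e^{ix},e^{-ix}),\qquad \chi_{x,y}(\lambda)=\diag(e^{iy},e^{-iy}). \]
A representation of $\pi_1(M)$ has \emph{boundary value} $(x,y)$ if its restriction to $\pi_1(\partial M)$ is conjugate to $\chi_{x,y}$. Boundary values are defined up to $(2\pi\Z)^2$ and the involution $\iota(x,y)=(-x,-y)$. Abelian representations have $y\in2\pi\Z$, since $\lambda$ is nullhomologous. Multiplying a representation by the nontrivial character $H_1(M)\to\{\pm1\}$, which we call \emph{twisting}, adds $\pi$ to $x$ and fixes $y$.

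\begin{definition}
Let $C(K)\subset\R^2$ be the set of boundary values of irreducible $\SU(2)$ representations of $\pi_1(M)$, and let $\bC(K)$ be its closure. Let $B(K)\subset\R^2$ be the set of $(x,y)$ such that $(x,y)$ or $(x,y+\pi)$ is the boundary value of an irreducible $\SL(2,\C)$ representation.
\end{definition}

Note that $C(K)\subset B(K)$, and that both sets are invariant under $x\mapsto x+\pi$. If $Y$ is $S^3$ or $P$, then each irreducible $\SU(2)$ representation of $\pi_1(Y)$ sends $\lambda$ to a matrix with eigenvalues $e^{\pm iy}$ for a unique $y\in[0,\pi]$. We call this number its \emph{angle}, and we let $\Theta(K)$ be the list of angles, with one entry for each conjugacy class. This list has zero or two entries.

\begin{lemma}\label{lem:values}
Let $K$ be a knot in $S^3$ or $P$.
\begin{enumerate}
\item If $(x,y)\in\bC(K)\setminus C(K)$, then $y\in2\pi\Z$ and $e^{2ix}$ does not have order $1$, $2$, $3$, or $5$.
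\item If $x\in\pi\Z$ and $0\leq y\leq\pi$, then $(x,y)\in\bC(K)$ if and only if $y\in\Theta(K)$. In this case $e^{2iy}$ has order $1$, $2$, $3$, or $5$.
\item $\Theta(K)$ does not contain both $0$ and $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $(x,y)$ is the boundary value of an abelian representation which is a limit of irreducible ones. Then $y\in2\pi\Z$, and $\Delta_K(e^{2ix})=0$ by \cite[Theorem~19]{klassen}, whose proof applies in any homology sphere. Since $\Delta_K(1)=1$, no root of $\Delta_K$ is $1$ or a root of unity of prime order.

For the second claim, the first shows that $\bC(K)$ and $C(K)$ agree along $x\in\pi\Z$. Up to twisting, a representation with such a boundary value kills $\mu$, and so is a representation of $\pi_1(Y)$. For the third, an angle of $0$ means that $\lambda$ is trivial in $\pi_1(P)$, by faithfulness, and then both angles are $0$.
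\end{proof}

The representations of a torus knot lie along a line, and for the trefoil we will need to know that they fill almost all of it.

\begin{lemma}\label{lem:line}
Suppose that the exterior of $K\subset P$ is homeomorphic to that of a trefoil. Then for some $\epsilon=\pm1$ we have
\[ B(K)\supset\{(x,y)\mid 6x+5\epsilon y\in\pi\Z,\ y\notin\pi\Z\}. \]
\end{lemma}

\begin{proof}
Let $m$ be the meridian of the trefoil and $f=m^6\lambda$ its Seifert fiber, suitably oriented. Then $\mu^{\pm1}=m\lambda^n$ for some $n$, and $|6n-1|=5$ because the filling along $\mu$ is $P$. Thus $f^{\pm1}=\mu^6\lambda^{5\epsilon}$. The irreducible $\SL(2,\C)$ representations of the trefoil group send $f$ to $-1$, and $\tr\rho(m)$ takes every value other than $\pm\sqrt3$ on them.

Take $(x,y)$ in the set above. After adding $\pi$ to $y$ if needed, we have $\chi_{x,y}(f)=-1$. Write $\chi_{x,y}(m)=\diag(z,z^{-1})$. Then $e^{iy}=-z^{-6}$, so $z^6\neq\pm1$, and hence $z+z^{-1}\notin\{\pm2,\pm\sqrt3\}$. There is therefore an irreducible $\rho$ with $\rho(m)=\diag(z,z^{-1})$ and $\rho(f)=-1$. It restricts to $\chi_{x,y}$, since $m$ and $f$ generate $\pi_1(\partial M)$.
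\end{proof}

\section{Surgeries on knots in the Poincar\'e sphere}\label{sec:test}

In this section $Y$ is $S^3$ or $P$. We regard boundary values as points of the torus $\mathbb{T}=(\R/2\pi\Z)^2$. The annulus $\mathbb{A}=(\R/2\pi\Z)\times[0,\pi]$ is a fundamental domain for $\iota$.

Fix an integer $n$, and let $Y'$ be the Dehn filling of $M$ along $\mu\lambda^n$. The $\SU(2)$ representations of $\pi_1(Y')$ are those of $\pi_1(M)$ with boundary value on the circle
\[ L=\{x+ny=0\}\subset\mathbb{T}. \]
We will replace $L$ with a more convenient curve.

\begin{definition}
A \emph{test arc} for $Y'$ is a smoothly embedded arc $c\subset\mathbb{A}$ such that:
\begin{itemize}
\item $c$ meets $\partial\mathbb{A}$ only at its endpoints, and is homotopic rel endpoints to $L\cap\mathbb{A}$;
\item near its endpoints, and near each point of $c\cap\bC(K)$, the arc $c$ lies in one of the vertical lines $x\in\pi\Z$.
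\end{itemize}
We let $k(c)$ be the number of conjugacy classes of irreducible $\SU(2)$ representations of $\pi_1(M)$ with boundary value on $c$.
\end{definition}

\begin{proposition}\label{prop:test}
If $c$ is a test arc for $Y'$, then $\dim I_*(Y')\leq k(c)$. If moreover $k(c)\leq1$, then $I_*(Y')=0$ and $Y'$ is an instanton L-space.
\end{proposition}

We first recall how holonomy perturbations move $L$. A \emph{shear} is the time-one Hamiltonian flow on $(\mathbb{T},dx\wedge dy)$ of a function $h(px+qy)$, where $p$ and $q$ are coprime and $h$ is smooth, even, and $2\pi$-periodic. Shears commute with $\iota$.

Given a finite composition $\phi$ of shears, there is a holonomy perturbation of the Chern--Simons functional of $Y'$, supported in a collar of $\partial M$ and depending continuously on the functions $h$, with the following property. Restriction to $M$ identifies its critical points with the conjugacy classes of representations $\pi_1(M)\to\SU(2)$ whose boundary values lie on $\phi(L)$. This is \cite[\S4]{zentner}, which iterates a lemma of Floer \cite[Lemma~5]{braam-donaldson}. The same correspondence holds at the linearized level (see \cite{herald}). That is, a critical point is nondegenerate if and only if every cocycle in $Z^1(\pi_1(M);\ad\rho)$ which satisfies the linearized boundary condition is a coboundary.

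The next lemma is a form of the approximation theorems in \cite{zentner,sz-pillowcase}.

\begin{lemma}\label{lem:approx}
Let $c$ be a test arc. There is a smooth isotopy of embedded circles $L_t\subset\mathbb{T}$ from $L_0=L$ to $L_1=c\cup\iota(c)$, each of which meets $\{y=0\}$ only at the origin and does so transversely. Moreover, $L_t$ can be approximated in $C^1$, uniformly in $t$, by $\phi_t(L)$, where $\phi_t$ is a composition of a fixed number of continuously varying shears and $\phi_0$ is the identity.
\end{lemma}

\begin{proof}
Homotopic arcs in an annulus are isotopic. We choose an isotopy from $L\cap\mathbb{A}$ to $c$ through arcs which are straight and transverse to $\partial\mathbb{A}$ near their endpoints, and take the union with its image under $\iota$. We may parametrize the resulting circles by maps $e_t:\R/2\pi\Z\to\mathbb{T}$ with $e_t(-s)=-e_t(s)$.

The function $(dx\wedge dy)(\partial_te_t,\partial_se_t)$ is odd in $s$, so it is the derivative of an even function on the circle. Extend the latter to an $\iota$-invariant function $H_t$ on $\mathbb{T}$. With the appropriate sign, the Hamiltonian flow of $H_t$ carries $L_0$ to $L_t$.

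Since $H_t$ is $\iota$-invariant, its Fourier series involves only the functions $\cos(px+qy)$, and each of these generates a flow by shears. We truncate the series, freeze its coefficients on short time intervals, and on each interval flow along its terms one after another. As the truncation is refined and the intervals shrink, the result converges to the flow of $H_t$ in $C^1$, uniformly in $t$, by the Lie--Trotter product formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Take $\phi_t$ as in Lemma~\ref{lem:approx}, with the approximation as close as we like.

We begin with the reducibles. Each $\phi_t(L)$ meets $\{y=0\}$ only at the origin, and transversely. An abelian representation of $\pi_1(M)$ is determined by its boundary value, and cocycles at the trivial representation vanish on $\lambda$. So for every $t$, the trivial connection is the only reducible critical point, and it is nondegenerate. These are the conditions under which Floer homology is defined for a given perturbation and is unchanged by nearby ones; see \cite{braam-donaldson} and \cite[Chapter~5]{donaldson}. The perturbation associated with $\phi_1$ therefore computes $I_*(Y')$.

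Next we consider the irreducibles. By compactness, any representation with boundary value on $\phi_1(L)$ is, up to conjugacy, close to a representation $\rho$ with boundary value $(x_0,y_0)\in c$. Such a $\rho$ is either trivial or one of the $k(c)$ irreducible representations. In both cases $x_0\in\pi\Z$, so $\rho(\mu)=\epsilon$ for some $\epsilon=\pm1$, and $\rho$ is a representation of $\pi_1(Y)$ up to twisting. We claim that there is at most one critical point near $\rho$, and that it is nondegenerate.

Near $\pm(x_0,y_0)$ the curve $L_1$ is vertical. So $\phi_1(L)$ is a graph $x=x_0+g(y)$ there, where $g$ is odd, $2\pi$-periodic, and small in $C^1$. Define a conjugation-equivariant map $\Psi$, from a neighborhood of the conjugacy class of $\rho(\lambda)$ to $\SU(2)$, by
\[ \Psi\big(\diag(e^{iy},e^{-iy})\big)=\diag(e^{ig(y)},e^{-ig(y)}). \]
This map is smooth and $C^1$-close to the constant map $1$. That remains true when $\rho(\lambda)=\pm1$, because $g$ is then odd about $y_0$. A representation $\sigma$ near $\rho$ has boundary value on $\phi_1(L)$ if and only if
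\begin{equation}\label{eq:boundary}
\sigma(\mu)=\epsilon\,\Psi(\sigma(\lambda)).
\end{equation}

Choose a presentation of $\pi_1(M)$ with $N$ generators, and view its relations together with \eqref{eq:boundary} as a system of equations on $\SU(2)^N$. When $\Psi\equiv1$, the kernel of the derivative of this system at $\rho$ is $Z^1(\pi_1(Y);\ad\rho)$. Since $\pi_1(Y)$ is finite, this is the space of coboundaries, which is the tangent space to the conjugation orbit of $\rho$. The restriction of the system to a slice transverse to the orbit is thus an immersion at $\rho$. It follows that on a fixed neighborhood of $\rho$ in the slice, every sufficiently $C^1$-close system is an injective immersion. Injectivity shows that there is at most one solution up to conjugacy, and immersivity shows that this solution is nondegenerate. This proves the claim.

The only solution near the trivial representation is the trivial one, so we have a complex for $I_*(Y')$ with at most $k(c)$ generators. The number of generators is even, by Theorem~\ref{thm:floer}, so if $k(c)\leq1$ then there are none. In that case the same perturbation, applied to $Y'\#T^3$, gives a complex for $I^\#(Y')$ with a single generator, coming from the trivial connection.
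\end{proof}

We apply this to knots whose representations fail to cross the square $Q=[0,\pi]^2$ from bottom to top.

\begin{definition}
A \emph{free path} for $K$ is a path in $[0,\pi]\times(0,\pi)$ which joins the side $x=0$ to the side $x=\pi$ and is disjoint from $\bC(K)$.
\end{definition}

\begin{theorem}\label{thm:free}
Let $K$ be an essential knot in $Y$, where $Y$ is $S^3$ or $P$. If $K$ has a free path, then $Y=P$ and $M$ is homeomorphic to the exterior of a trefoil.
\end{theorem}

\begin{proof}
Since $\bC(K)$ is closed, we may take the free path to be a smooth embedded arc $\gamma$ from $(0,y_0)$ to $(\pi,y_1)$ whose interior lies in the interior of $Q$. Its translate by $(\pi,0)$ also avoids $\bC(K)$. By Lemma~\ref{lem:values}, neither $y_0$ nor $y_1$ belongs to $\Theta(K)$.

\vspace{1em}\noindent
\underline{Case 1}: No entry of $\Theta(K)$ lies between $y_0$ and $y_1$.\\

The vertical segment from $(\pi,y_1)$ to $(\pi,y_0)$ avoids $\bC(K)$, by Lemma~\ref{lem:values}. The union of $\gamma$, this segment, and their translates by $(\pi,0)$ is an essential embedded circle in the interior of $\mathbb{A}$ which is disjoint from $\bC(K)$. We perturb it to be smooth and to cross the arc $c_0=\{0\}\times[0,\pi]$ once, transversely.

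Let $c$ be the image of $c_0$ under the square of a Dehn twist about this circle, supported away from $\bC(K)$. Then $x$ changes by $\pm4\pi$ along $c$, so $c$ is a test arc for a $\pm\frac14$-surgery $Y'$ on $K$. The only irreducible representations with boundary value on $c$ are those of $\pi_1(Y)$, so $k(c)\leq2$. Proposition~\ref{prop:test} now gives
\[ \dim I_*(Y)+\dim I_*(Y')\leq2+2, \]
which contradicts Lemma~\ref{lem:cable}.

\vspace{1em}\noindent
\underline{Case 2}: Some entry of $\Theta(K)$ lies between $y_0$ and $y_1$.\\

Here $\Theta(K)$ is nonempty, so $Y=P$. Replacing $\mu$ with $\mu^{-1}$ exchanges the roles of $y_0$ and $y_1$, so we may assume that $y_0<y_1$. Let $c$ run vertically from $(0,0)$ to $(0,y_0)$, then along $\gamma$, and then vertically from $(\pi,y_1)$ to $(\pi,\pi)$, with its two corners smoothed. This is a test arc for a $\pm1$-surgery $Y'$ on $K$.

The irreducible representations with boundary value on $c$ are the representations of $\pi_1(P)$ with angle less than $y_0$, and the twists of those with angle greater than $y_1$. One of the two angles lies between $y_0$ and $y_1$, so $k(c)\leq1$. By Proposition~\ref{prop:test}, the surgery $Y'$ is an instanton L-space with $I_*(Y')=0$. Proposition~\ref{prop:trefoil} then identifies $M$ with a trefoil exterior.
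\end{proof}

\section{Splices: the proof of Theorem~\ref{thm:splice}}\label{sec:splice}

Let $K_1\subset Y_1$ and $K_2\subset Y_2$ be as in Theorem~\ref{thm:splice}, and write their splice as $Y=M_1\cup_TM_2$. We orient the peripheral curves so that $\mu_1=\lambda_2$ and $\lambda_1=\mu_2$. The two coordinate systems on boundary values then differ by the swap
\[ s(x,y)=(y,x). \]

\begin{lemma}\label{lem:glue}
If $B(K_1)$ meets $s(B(K_2))$, then $\pi_1(Y)$ has an $\SL(2,\C)$ representation which is irreducible on both $M_1$ and $M_2$, and $X(Y)$ has positive dimension.
\end{lemma}

\begin{proof}
By hypothesis there are irreducible representations $\rho_1$ and $\rho_2$ of $\pi_1(M_1)$ and $\pi_1(M_2)$ with boundary values $(x,y+j\pi)$ and $(y,x+k\pi)$, for some integers $j$ and $k$. After twisting, these become $(x+k\pi,y+j\pi)$ and $(y+j\pi,x+k\pi)$. So we may assume that $\rho_1$ and $\rho_2$ are equal and diagonal on $\pi_1(T)$.

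For each diagonal matrix $D\in\SL(2,\C)$, we can glue $\rho_1$ to $D\rho_2D^{-1}$ to get an irreducible representation $\rho_D$ of $\pi_1(Y)$. A matrix conjugating $\rho_D$ to $\rho_{D'}$ commutes with $\rho_1$, so it is $\pm1$. Then $D^{-1}D'$ commutes with $\rho_2$, so $D'=\pm D$. The $\rho_D$ thus have infinitely many distinct characters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:splice}]
By Lemma~\ref{lem:glue}, it suffices to derive a contradiction from the assumption that
\begin{equation}\label{eq:disjoint}
B(K_1)\cap s(B(K_2))=\emptyset.
\end{equation}

We first claim that $\bC(K_1)\cap Q$ is disjoint from $s(\bC(K_2))$. Suppose that $(x,y)$ belongs to both. By \eqref{eq:disjoint} and symmetry, we may assume that $(x,y)\notin C(K_1)$. Then Lemma~\ref{lem:values}(1) says that $y=0$ and that $e^{2ix}$ does not have order $1$, $2$, $3$, or $5$. But $(0,x)\in\bC(K_2)$, which contradicts Lemma~\ref{lem:values}(2).

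Next we claim that one of the two knots has a free path. If $A\subset Q$ is compact and no component of $A$ meets both the top and bottom of $Q$, then some path joins the left and right sides while avoiding $A$, the top, and the bottom. So if neither knot had a free path, then each $\bC(K_i)\cap Q$ would contain a compact connected set $A_i$ meeting the top and bottom. But $s(A_2)$ would then join the left and right sides, and so it would meet $A_1$. This contradicts the first claim.

We may therefore assume that $K_1$ has a free path. By Theorem~\ref{thm:free}, we have $Y_1=P$, and $M_1$ is a trefoil exterior. After reversing $\mu_1=\lambda_2$ if necessary, Lemma~\ref{lem:line} gives
\begin{equation}\label{eq:line1}
B(K_1)\supset\{(x,y)\mid6x-5y\in\pi\Z,\ y\notin\pi\Z\}.
\end{equation}
In particular, $s(B(K_1))$ contains the interiors of the two segments
\[ \sigma_0\ \text{from }(0,0)\text{ to }(\pi,\tfrac{5\pi}6),\qquad \sigma_1\ \text{from }(0,\tfrac\pi6)\text{ to }(\pi,\pi). \]

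These interiors avoid $\bC(K_2)$, by \eqref{eq:disjoint} and Lemma~\ref{lem:values}(1). The endpoints $(\pi,\frac{5\pi}6)$ and $(0,\frac\pi6)$ avoid it by Lemma~\ref{lem:values}(2), since $e^{2iy}$ has order $6$ at both. At least one of the corners $(0,0)$ and $(\pi,\pi)$ avoids it by parts (2) and (3) of that lemma. So one of the closed segments $\sigma_j$ is disjoint from $\bC(K_2)$. Moving its corner endpoint a little way along the vertical side of $Q$ turns it into a free path for $K_2$.

Theorem~\ref{thm:free} now applies to $K_2$ as well, and Lemma~\ref{lem:line} gives
\begin{equation}\label{eq:line2}
s(B(K_2))\supset\{(x,y)\mid5\epsilon x+6y\in\pi\Z,\ x\notin\pi\Z\}
\end{equation}
for some $\epsilon=\pm1$. The system
\[ 6x-5y\equiv5\epsilon x+6y\equiv0\pmod\pi \]
has determinant $36+25\epsilon\in\{11,61\}$, so it has a solution $(x,y)\notin(\pi\Z)^2$. Since $5$ and $6$ are coprime, if either coordinate of a solution lies in $\pi\Z$ then so does the other. Neither coordinate of our solution lies in $\pi\Z$, then, and it belongs to both \eqref{eq:line1} and \eqref{eq:line2}. This contradicts \eqref{eq:disjoint}.
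\end{proof}

\section{Dense representations: the proof of Theorem~\ref{thm:main}}\label{sec:main}

By geometrization, $S^3$ and $P$ are the only homology spheres with finite fundamental group. We pass to a minimal counterexample using the following theorem of Rong \cite[Theorem~3.9]{rong}, as in \cite{gsz}:

\begin{theorem}\label{thm:rong}
In any infinite sequence $Z_1\to Z_2\to Z_3\to\cdots$ of degree-one maps between closed, oriented 3-manifolds, all but finitely many of the maps are homotopy equivalences.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose that $X(Y)$ is finite. Let $\mathcal{D}$ be the set of homology spheres with infinite fundamental group onto which $Y$ has a degree-one map. It contains $Y$. By Theorem~\ref{thm:rong}, there is a $Z\in\mathcal{D}$ such that every degree-one map from $Z$ to a member of $\mathcal{D}$ is a homotopy equivalence. Thus if a degree-one map from $Z$ to a homology sphere is not $\pi_1$-injective, its target is $S^3$ or $P$. Degree-one maps are $\pi_1$-surjective, so $X(Z)$ is finite.

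Suppose that $Z$ is a nontrivial connected sum. Collapsing either summand shows that both are $P$. Conjugating an irreducible representation of one summand, while fixing one of the other, then yields infinitely many characters. So $Z$ is prime, and hence irreducible.

Suppose next that $Z$ contains an incompressible torus $T$. Then $Z=M_1\cup_TM_2$, where each $M_i$ is an irreducible homology solid torus with incompressible boundary, and the longitudes $\lambda_1$ and $\lambda_2$ form a basis of $H_1(T)$. In other words, $Z$ is the splice of essential knots in the homology spheres
\[ Y_1=M_1(\lambda_2),\qquad Y_2=M_2(\lambda_1). \]
Pinching $M_2$ onto a solid torus gives a degree-one map $Z\to Y_1$. This map kills $\lambda_2$, which is nontrivial in $\pi_1(Z)$, so $Y_1$ is $S^3$ or $P$. The same is true of $Y_2$. Theorem~\ref{thm:splice} then says that $X(Z)$ is infinite, a contradiction.

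So $Z$ is irreducible and contains no incompressible torus. By geometrization, it is either hyperbolic or a Brieskorn sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to find a representation $\rho$ and an element $g\in\pi_1(Y)$ with
\begin{equation}\label{eq:trace}
\tr\rho(g)\notin[-2,2].
\end{equation}
Indeed, the image of such a $\rho$ is not conjugate into $\SU(2)$. It is also infinite, and hence Zariski dense because it is perfect.

We apply Theorem~\ref{thm:dichotomy}. The variety $X(Y)$ is affine, with coordinates given by the traces of finitely many elements. If it has positive dimension, then one of these traces is unbounded and \eqref{eq:trace} follows.

Otherwise $\pi_1(Y)$ surjects onto a cocompact Kleinian group or a hyperbolic triangle group. Either one is a subgroup of $\PSL(2,\C)$ containing a loxodromic element. The resulting representation lifts to $\SL(2,\C)$ because $H^2(Y;\Z/2)=0$, and the lift satisfies \eqref{eq:trace}.
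\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quotients}]
Take $\rho$ and $g$ as in \eqref{eq:trace}, so that $\rho(g)^{60}\neq1$. The representations satisfying this inequality form a nonempty variety defined over $\mathbb{Q}$, so one of them takes values in $\SL(2,k)$ for a number field $k$. The primes $p$ which split completely in $k$ have positive density. For all but finitely many of them, reduction modulo a prime above $p$ gives a representation
\[ \rho_p:\pi_1(Y)\to\SL(2,\F_p) \]
with $\rho_p(g)^{60}\neq1$.

The image of $\rho_p$ is perfect. By Dickson's classification, for $p>5$ a proper perfect subgroup of $\SL(2,\F_p)$ is trivial or binary icosahedral, and so has exponent dividing $60$. Thus $\rho_p$ is surjective, and $\pi_1(Y)$ maps onto $\PSL(2,p)$.
\end{proof}

\end{document}
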